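\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,cite}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\Mx}{\mathcal{M}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\e}{\varepsilon}
\newcommand{\br}{\bar\rho}
\newcommand{\I}{\mathrm{i}}
\newcommand{\dx}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defin}[prop]{Definition}
\newtheorem{cor}[prop]{Corollary}

\title{Local equilibrium in the TASEP with arbitrary initial configurations and the optimal relaxation exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

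\begin{document}
\maketitle \sloppy

\begin{abstract}
We determine how fast the totally asymmetric simple exclusion process (TASEP) on $\Z$ reaches local equilibrium when nothing is assumed on the initial configuration. On average over an interval of length $t$, the law of a fixed window at time $t$ is within $t^{-1}$ of an exchangeable law and within $t^{-2/3}$ of a mixture of Bernoulli measures, up to powers of $\log t$. Shocks, empty regions and jammed regions are allowed. The same rates hold uniformly over all translation invariant initial laws, and both exponents are optimal. As a consequence, the mean density profile always has polylogarithmic total variation on intervals of length $t$.
\end{abstract}

\section{Introduction}
In the totally asymmetric simple exclusion process (TASEP), each site of $\Z$ holds at most one particle. Every particle tries at rate one to move one step to the right, and the attempt fails if that site is occupied. By a theorem of Liggett~\cite{Lig76}, the translation invariant stationary measures are the mixtures of the Bernoulli product measures $\nu_r$, $r\in[0,1]$. Equivalently, they are the exchangeable measures.

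On large scales the density $u$ solves the Burgers equation $\partial_t u+\partial_x(u(1-u))=0$~\cite{Rez91,Sep98}. Behind this equation is \emph{local equilibrium}: after a long time, the process seen from a typical site is close to one of the above measures, whatever the initial configuration. In this paper we ask how close.

The qualitative picture is well understood. Every limit point of the law of the process is stationary~\cite{Mou95}, and initial configurations with a density, in a suitable sense, converge to the corresponding $\nu_r$~\cite{BM06}. These results give no rate. For arbitrary translation invariant initial laws, the entropy production bound of~\cite{GPV88} gives the rate $t^{-1/2}$ for the distance from exchangeability, after an average over time. For the symmetric process, rates for mixing initial laws were obtained in~\cite{BCP21}.

For the TASEP at a fixed time, quantitative results come from couplings in exponential last passage percolation. In the point-to-point problem of size $t$, the increments in a box of side $\delta t^{2/3}$ are within $\Or(\delta^{3/8})$ of stationary ones in total variation~\cite{BBS21}. The exponent was raised to $1/2$, up to a logarithm, in~\cite{BF22}, for initial data whose geodesics are localized around one direction. For a fixed window this corresponds to $t^{-1/3}$, the size of the fluctuations of that direction. A faster relaxation is expected: Krug and Meakin~\cite{KM90} predicted that the speed of a flat growing interface, which here is the current, approaches its limit like $t^{-2/3}$.

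We make no assumption on the initial configuration. Let $\mu_{t,x}$ be the law at time $t$ of the $\ell$ sites to the right of $x$. Among the laws on $\{0,1\}^\ell$, let $\Ex$ be the exchangeable ones and $\Mx\subset\Ex$ the mixtures of Bernoulli measures. Theorem~\ref{ThmMain} states that
\begin{equation}\label{eqIntro}
\frac1t\sum_{0\le x\le t}\dist(\mu_{t,x},\Ex)\le t^{-1+o(1)},\qquad
\frac1t\sum_{0\le x\le t}\dist(\mu_{t,x},\Mx)\le t^{-2/3+o(1)},
\end{equation}
uniformly in the initial configuration. Theorem~\ref{ThmInvariant} shows that neither exponent can be improved. Thus the two descriptions of equilibrium, which agree on $\Z$, are approached at different speeds on a finite window. The average over $x$ cannot be removed, since the configuration $\ldots000111\ldots$ never moves. We do not determine the correct logarithmic factors.

\vspace{1em} \emph{Reformulation of the result}. Consider a translation invariant initial law with density $\rho$, and let $j(t)$ be the mean current at time $t$. For a mixture of Bernoulli measures with density $\rho$, the variance of the mixing measure is $\rho(1-\rho)$ minus the current. Hence (\ref{eqIntro}) gives, for every local function $f$,
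\begin{equation}
\big|\E f(\eta_t)-\nu_\rho(f)\big|\le C_f\,|j(t)-\rho(1-\rho)|+t^{-2/3+o(1)}.
\end{equation}
Down to the Krug--Meakin scale, the relaxation of all local observables is therefore controlled by that of the current.

\vspace{1em} \emph{New features}. We read local statistics off the one-point distribution of the height after a few extra steps of the discrete time TASEP with sequential update. This distribution has a determinantal form of Sch\"utz type~\cite{Sch97,RS05,BFP07}, which becomes a Fredholm series after a biorthogonalization~\cite{Sas05,BFPS07,BFP07,MQR21}. For general data the direct bound on this series is far too weak. However, in another range of its parameters the same series describes a TASEP with additional slow particles, so there it lies in $[0,1]$. An inequality for polynomials transfers this bound to the parameters we need. Such a use of an a priori bound is in the spirit of the polynomial method of~\cite{CGTH24}.

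This argument requires the geodesics to have a well defined direction, which fails near shocks. We therefore wait until a stopping time $t-s$ at which they have one. A microscopic form of Oleinik's one-sided inequality shows that this has not yet happened at time $t-s$ only for a fraction of about $s/t$ of the sites.

\vspace{1em} \emph{Outline}. The results are stated in Section~\ref{SectModel}. Section~\ref{SectDet} contains the determinantal formula and its relation to local functions, and Section~\ref{SectOrtho} turns it into a Fredholm series. The upper bounds are proved in Section~\ref{SectAsympt} and the lower bounds in Section~\ref{SectLower}. Appendix~\ref{AppStep} derives the concentration estimate we use from known tail bounds.

\section{Model and results}\label{SectModel}
A configuration is an element $\eta\in\{0,1\}^\Z$, with $\eta(x)=1$ if $x$ is occupied. Each bond $(x,x+1)$ carries an independent Poisson clock of rate one. When it rings, a particle at $x$ moves to $x+1$ if that site is empty. We write $\eta_t$ for the process, $\mathcal L$ for its generator, and $\tau_x\eta=\eta(x+\cdot)$. For a local function $f$, the function $\Phi_f(r)=\nu_r(f)$ is a polynomial in $r$.

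Fix $\ell\ge1$. Let $\mu_{t,x}$ be the law of $(\eta_t(x+1),\ldots,\eta_t(x+\ell))$, let $\Ex$ and $\Mx$ be as above, and let $\dist$ be the total variation distance.

\begin{thm}\label{ThmMain}
There is a constant $C=C(\ell)$ such that, for every initial configuration and every $t\ge3$,
\begin{align}
\sum_{0\le x\le t}\dist(\mu_{t,x},\Ex)&\le C(\log t)^C,\label{eqMain1}\\
\sum_{0\le x\le t}\dist(\mu_{t,x},\Mx)&\le C\,t^{1/3}(\log t)^C.\label{eqMain2}
\end{align}
\end{thm}

Entropy solutions of the Burgers equation have bounded variation on intervals of length $t$ at time $t$. The case $\ell=2$ of (\ref{eqMain1}) is a version of this fact at the level of single sites.
\begin{cor}
For every initial configuration and every $t\ge3$,
\begin{equation}
\sum_{0\le x\le t}\big|\E\eta_t(x+1)-\E\eta_t(x)\big|\le C(\log t)^C.
\end{equation}
\end{cor}

Let $D_\Ex(t)$ and $D_\Mx(t)$ be the suprema of $\dist(\mu_{t,0},\Ex)$ and $\dist(\mu_{t,0},\Mx)$ over all translation invariant initial laws.

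\begin{thm}\label{ThmInvariant}
For $\ell\ge4$ there are constants $c,C>0$ such that, for $t$ large enough,
\begin{equation}
\frac ct\le D_\Ex(t)\le\frac{(\log t)^C}{t},\qquad
\frac{c}{t^{2/3}}\le D_\Mx(t)\le\frac{(\log t)^C}{t^{2/3}}.
\end{equation}
\end{thm}

For periodic configurations the proof gives convergence to a single Bernoulli measure.
\begin{cor}\label{CorPeriodic}
Let $\eta_0$ be periodic with density $\rho$, and let $f$ be local. Then $|\E f(\eta_t)-\Phi_f(\rho)|\le t^{-2/3}(\log t)^C$ for some $C$ and all large $t$.
\end{cor}

\noindent{\bf Height function}. A \emph{profile} is a function $h:\Z\to\Z$ with $h(x-1)-h(x)=\eta(x)$. A jump from $x$ to $x+1$ raises $h(x)$ by one. The particle at site $x$ has label $h(x-1)$, so labels increase from right to left. If particle $n$ is at $X_n$, we put $m_n=X_n+n-1$. This sequence is nonincreasing, and
\begin{equation}
m_n\ge m\quad\Longleftrightarrow\quad h(m-n)\ge n.
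\end{equation}

The \emph{step at $y$} is the profile $(y-\cdot)_+$. Let $\xi_{t_1,t_2}(y,x)$ be the height at time $t_2$ and site $x$ of the process started at time $t_1$ from the step at $y$, all processes using the same clocks. The dynamics commutes with minima of profiles, and one has the variational formula~\cite{Sep98}
\begin{equation}\label{eqEnvelope}
h_{t_2}(x)=\min_{y\in\Z}\big[h_{t_1}(y)+\xi_{t_1,t_2}(y,x)\big].
\end{equation}
The dynamics also preserves the sitewise order of configurations. In particular,
\begin{equation}\label{eqMonge}
x\mapsto\xi_{t_1,t_2}(y,x)-\xi_{t_1,t_2}(y',x)\quad\text{is nonincreasing if }y>y'.
\end{equation}

\section{Determinantal formula}\label{SectDet}
In a \emph{sequential update} with parameter $p\in[0,1]$, the particles are visited from right to left. Each attempts one jump with probability $p$, and succeeds if the next site is empty at that moment. We also need particles with different speeds. A particle of rate $a$ attempts jumps at rate $a$ in continuous time, and with probability $pa/(1-p+pa)$ in a sequential update.

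The next lemma is a summed form of the determinants of~\cite{Sch97,RS05,RS06}. We verify it directly, following the proof of Lemma~3.1 in~\cite{BFP07}.

\begin{lem}\label{LemDet}
Let particles $1,\ldots,M$ have rates $a_1,\ldots,a_M>0$ and start from $m_1\ge\cdots\ge m_M$. Run them for time $s$, and then apply sequential updates with parameters $p_1,\ldots,p_q$. The probability that finally $m_M\ge m$ is
\begin{equation}\label{eqDet}
\det\bigg[\frac{1}{2\pi\I}\oint\pi_{i-1}(\zeta)\,c_j(\zeta)\,\dx\zeta\bigg]_{1\le i,j\le M},\qquad
c_j(\zeta)=\frac{\omega(\zeta)\,\zeta^{m_j}}{\omega(a_j)\,a_j^{m_j}\,\pi_j(\zeta)}.
\end{equation}
Here $\pi_j(\zeta)=\prod_{i\le j}(\zeta-a_i)$ and $\omega(\zeta)=e^{s\zeta}\zeta^{-m}\prod_{l}(1-p_l+p_l\zeta)$. The contour is anticlockwise and encloses $0$ and all the $a_j$.
\end{lem}
\begin{proof}
Regard (\ref{eqDet}) as a function $D$ of $(m_1,\ldots,m_M)\in\Z^M$. Raising $m_j$ by one multiplies $c_j$ by $\zeta/a_j$. If $m_j=m_{j-1}$, then $(\zeta/a_j-1)c_j$ is a multiple of $c_{j-1}$. Thus a blocked jump does not change $D$.

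Let $s=q=0$. If $m_M\ge m$, the matrix is triangular with unit diagonal. If $m_M<m$, the integrands in the last column are $\Or(\zeta^{-2})$ at infinity, so $D=0$.

Including the factor of $\omega$ with parameter $p$ multiplies $c_j$ by $1-p'+p'\zeta/a_j$, where $p'=pa_j/(1-p+pa_j)$. By multilinearity, this averages $D$ over independent jumps of the particles. For $j=2,\ldots,M$ in turn we may drop the jump of particle $j$ if it is blocked, and what remains is the sequential update. This proves the case $s=0$ by induction on $q$.

Finally, $\partial_sc_j=a_j(\zeta/a_j-1)c_j$, so $D$ solves the backward equation. It grows at most exponentially in the $m_j$, while the displacements are bounded by Poisson variables. Hence it is the expectation of its initial value.
\end{proof}

We now relate sequential updates to local functions, for particles of rate one. Given $n$ and $m$, let $\lambda^{n,m}$ be the partition with parts $(m-m_{n+1-i})_+$, $i\ge1$. Its cells are the jumps still needed to reach $m_n\ge m$. Let $G_\lambda(p_1,\ldots,p_q)$ be the probability that $q$ sequential updates perform all these jumps. It is a polynomial depending only on $\lambda=\lambda^{n,m}$. (Such polynomials are of Grothendieck type, see~\cite{MS13,IMS23}.)

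To compute $G_\lambda$, assign to each cell the update at which it is performed. An assignment is strictly monotone along rows and weakly monotone along columns. Its probability is the product of the assigned $p_l$, times at most $q|\lambda|$ factors of the form $1-p_l$. Therefore
\begin{equation}\label{eqSchur}
G_\lambda=s_{\lambda'}(p_1,\ldots,p_q)+\text{terms of degree larger than }|\lambda|,
\end{equation}
where $s_{\lambda'}$ is the Schur polynomial of the conjugate shape. Moreover, $|G_\lambda|\le(C_q\max_l|p_l|)^{|\lambda|}$ for complex $|p_l|\le1$.

Let $\lambda$ have $k\ge1$ rows. Let $e_\lambda(\eta)$ be the indicator that the occupied sites in $[1-\lambda_1,k]$ are exactly the $i-\lambda_i$, $1\le i\le k$. This happens if and only if $\lambda^{n,n}=\lambda$ for some $n$, and this $n$ is unique. For a tuple $\alpha=(\alpha_1,\ldots,\alpha_q)$ of positive integers, define
\begin{equation}
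J_\alpha=\sum_{\lambda\ne\emptyset}\big([p_1^{\alpha_1}\cdots p_q^{\alpha_q}]G_\lambda\big)\,e_\lambda,
\end{equation}
where the bracket extracts a coefficient. By (\ref{eqSchur}) the sum is finite, so $J_\alpha$ is a local function. For $q=1$ we get $J_k=\eta(0)\cdots\eta(k-1)(1-\eta(k))$, with $\Phi_{J_k}(r)=r^k(1-r)$.

A \emph{second difference} is a translate of one of the functions
\begin{equation}\label{eqSecond}
J_\alpha\ \ (q\ge2),\qquad J_\alpha\circ\tau_{-1}-J_\alpha\ \ (q\ge1),\qquad \eta(-1)-\eta(0).
\end{equation}

\begin{lem}\label{LemDecomp}
Every local function is a finite linear combination of $1$, $\eta(0)$, the $J_k$, and second differences. Every second difference $f$ has $\Phi_f=0$.
\end{lem}
\begin{proof}
The translates of the $e_\lambda$ are the indicators of all words which begin with $1$ and end with $0$. In any word of length at least two, the first or the last letter can be flipped at the cost of a sign and of a shorter word. Hence $1$ and the translates of $\eta(0)$ and of the $e_\lambda$ span the local functions.

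The Schur polynomials of degree at most $d$ in $d$ variables are linearly independent. By (\ref{eqSchur}), the $G_\lambda(p_1,\ldots,p_d)$ with $0<|\lambda|\le d$ remain independent after truncation at degree $d$. So each $e_\lambda$ is a linear combination of the $J_\alpha$. Translations produce only second differences, which proves the first claim.

For the second claim we recall why $\nu_r$, $0<r<1$, is invariant under a sequential update with $p<1$. The update visits the bonds from right to left and turns $10$ into $01$ with probability $p$. Define $r'$ by $r(1-r')(1-p)=r'(1-r)$. One such move maps independent Bernoulli variables with parameters $(r,r')$ to independent ones with parameters $(r',r)$. Starting the sweep at a site with parameter $r'$, and sending this site to $+\infty$, gives the invariance.

Now $\sum_{\lambda\neq\emptyset}\nu_r(e_\lambda)G_\lambda$ is the mean number of particles crossing the bond $(0,1)$ in $q$ updates. By invariance it is a sum of functions of one $p_l$ each. The series converges for small complex $p_l$, so its mixed coefficients vanish.
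\end{proof}

\section{Orthogonalization}\label{SectOrtho}
Fix $0<\delta<\rho\le1/2$ and put $\br=1-\rho$. We use the variable $z=\br-\zeta$, the functions
\begin{equation}
\theta_1(z)=1+z/\rho,\qquad\theta_0(z)=1-z/\br,
\end{equation}
and the anticlockwise circles
\begin{equation}
\Gamma_-=\{|z+\rho|=\rho-\delta\},\qquad\Gamma_+=\{|z-\br|=\br-\delta\}.
\end{equation}
They lie in $\{\Re z\le-\delta\}$ and $\{\Re z\ge\delta\}$ respectively.

Let $h$ be a profile with no particle to the right of $b$ and with particle $n$ at site $a+1$. We keep the particles with labels at most $n$, all of rate one, and modify the system according to parameters $\sigma_1,\ldots,\sigma_q$ of two kinds.
\begin{enumerate}
\item[(1)] A parameter $\sigma\in[1/\rho,1/\delta)$ adds a particle of rate $\br+1/\sigma$. The added particles start at $a,a-1,\ldots$ and have labels $n+1,n+2,\ldots$
\item[(2)] A parameter $\sigma(p)=-p/(1-\rho p)$, $p\in[0,1]$, adds a sequential update with parameter $p$ after time $s$.
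\end{enumerate}
Let $F_{n,m}(\sigma_1,\ldots,\sigma_q)$ be the probability that the last particle $M$ ends with $m_M\ge m$.

\begin{prop}\label{PropSeries}
For all such parameters,
\begin{multline}\label{eqSeries}
F_{n,m}(\sigma_1,\ldots,\sigma_q)=\sum_{k\ge0}\frac1{k!}\oint_{\Gamma_-^k}\oint_{\Gamma_+^k}
\det\bigg[\frac1{v_j-u_i}\bigg]_{1\le i,j\le k}\\
\times\prod_{i=1}^k\bigg(\mathcal K(v_i,u_i)\prod_{l=1}^q\frac{1+\sigma_lv_i}{1+\sigma_lu_i}\bigg)\frac{\dx v_i\,\dx u_i}{(2\pi\I)^2},
\end{multline}
where
\begin{equation}\label{eqKernel}
\mathcal K(v,u)=\sum_{a\le y\le y'\le b}c_{y,y'}(v,u)\frac{\Omega_{y'}(v)}{\Omega_y(u)},\qquad
\Omega_y(z)=e^{-sz}\frac{\theta_1(z)^{n-h(y)}}{\theta_0(z)^{m-h(y)-y}}.
\end{equation}
The functions $c_{y,y'}$ do not depend on the $\sigma_l$ or on $q$, and $|c_{y,y'}|\le1/(2\delta)$ on $\Gamma_+\times\Gamma_-$.
\end{prop}

The statement is unchanged if we add one constant to $h$, $n$ and $m$. So we assume $h(b)=0$, and the labels start at $1$. Put $\Theta_y=\theta_1^{h(y)}\theta_0^{-h(y)-y}$, so that $\Theta_{y-1}/\Theta_y=\theta_{\eta(y)}$. Up to a constant, the function $\zeta^{m_j}/\pi_j(\zeta)$ of Lemma~\ref{LemDet} equals
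\begin{equation}
\varphi_j=\frac1{\Theta_{X_j-1}}\quad(j\le n),\qquad
\varphi_j=\frac{1}{\Theta_a\prod(1+\sigma z)}\quad(j>n),
\end{equation}
where the product is over the added particles with labels at most $j$.

We need a kernel which reproduces all these functions. Encoding the initial data in such a kernel is done in~\cite{Liu22}. The product of projections below is a contour integral form of the hitting time construction of~\cite{MQR21}.

\begin{lem}\label{LemOrtho}
There are functions $c_{y,y'}(v,u)$, analytic for $\Re u<0<\Re v$ and with the properties stated in Proposition~\ref{PropSeries}, such that $\chi(v,u)=\sum_{a\le y\le y'\le b}c_{y,y'}(v,u)\Theta_y(u)/\Theta_{y'}(v)$ satisfies
\begin{equation}\label{eqRepr}
\frac1{2\pi\I}\oint_{\Gamma_-}\chi(v,u)\varphi_j(u)\,\dx u=\varphi_j(v),\qquad v\in\Gamma_+,\quad 1\le j\le M.
\end{equation}
\end{lem}
\begin{proof}
For a rational function $\psi$, let $\Pp\psi$ be the sum of its principal parts at the poles with negative real part. Put $\Pi_y=\Theta_y^{-1}\Pp\Theta_y$.

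Let $j\le n$. For $y<X_j$ the function $\Theta_y\varphi_j$ is a polynomial, so $\Pi_y\varphi_j=0$. For $y=X_j$ it equals $1/\theta_1$, so $\Pi_y\varphi_j=\varphi_j$. For $j>n$ we have $\Pi_a\varphi_j=\varphi_j$. Hence every $\varphi_j$ is fixed by
\begin{equation}\label{eqProj}
1-(1-\Pi_b)\cdots(1-\Pi_a)=\sum_y\Pi_y-\sum_{y<y'}\Pi_{y'}(1-\Pi_{y'-1})\cdots(1-\Pi_{y+1})\Pi_y.
\end{equation}

Let $k_u(z)=1/(z-u)$. Outside $\Gamma_-$ we have $\Pp(\Theta_y\varphi_j)=\frac1{2\pi\I}\oint_{\Gamma_-}\Theta_y(u)\varphi_j(u)k_u\,\dx u$. Inserting this in (\ref{eqProj}) gives (\ref{eqRepr}), with $c_{y,y}(v,u)=k_u(v)$ and
\begin{equation}
c_{y,y'}(v,u)=-\big(\Pp\,\theta_{\eta(y')}^{-1}(1-\Pp)\,\theta_{\eta(y'-1)}^{-1}\cdots(1-\Pp)\,\theta_{\eta(y+1)}^{-1}k_u\big)(v),\quad y<y'.
\end{equation}
On rational functions in $L^2(\I\R,|\dx z|/2\pi)$, $\Pp$ is the orthogonal projection onto the Hardy space of the right half-plane. Also $|\theta_0|,|\theta_1|\ge1$ on $\I\R$. So all operators in this product are contractions. The vector $k_u$ is analytic in $u$ and has norm $(2|\Re u|)^{-1/2}$. Evaluation at $v$ has norm $(2\Re v)^{-1/2}$ on the Hardy space. This gives the analyticity and the bound.
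\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropSeries}]
Regard $\omega$ and $\pi_M$ as functions of $z$. The contour in (\ref{eqDet}) splits into $\Gamma_-$, around the zeros of $\pi_M$, and $\Gamma_+$, around $\zeta=0$. For a polynomial $Q$ of degree less than $M$, let $A_\pm Q$ be the vector with entries $\frac1{2\pi\I}\oint_{\Gamma_\pm}Q\omega\varphi_j\,\dx z$. The part of the matrix (\ref{eqDet}) coming from $\Gamma_-$ is triangular with unit diagonal. Therefore $F_{n,m}=\det(1+A_-^{-1}A_+)$.

The function $\chi(v,\cdot)/\omega$ is analytic inside $\Gamma_-$. Its Hermite interpolation polynomial at the zeros of $\pi_M$ is
\begin{equation}\label{eqHermite}
Q_v(z)=\frac1{2\pi\I}\oint_{\Gamma_-}\frac{\chi(v,u)}{\omega(u)\pi_M(u)}\,\frac{\pi_M(z)-\pi_M(u)}{z-u}\,\dx u.
\end{equation}
Since $\pi_M\varphi_j$ is analytic inside $\Gamma_-$, (\ref{eqRepr}) says that $A_-Q_v=(\varphi_j(v))_j$. Thus
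\begin{equation}
A_-^{-1}A_+Q=\frac1{2\pi\I}\oint_{\Gamma_+}Q(v)\omega(v)Q_v\,\dx v,
\end{equation}
and $F_{n,m}$ is the Fredholm determinant of the finite rank kernel $\omega(v)Q_v(v')$ on $\Gamma_+$.

For $z=v'\in\Gamma_+$, the term $\pi_M(u)$ in the numerator of (\ref{eqHermite}) does not contribute. Moreover, $\omega\pi_M/\Theta_y$ equals $\Omega_y(z)\prod_l(1+\sigma_lz)$ up to a constant independent of $y$. Expanding the Fredholm determinant gives (\ref{eqSeries}).
\end{proof}

\section{Asymptotic analysis}\label{SectAsympt}
\subsubsection*{Proof of Theorem~\ref{ThmMain}}
We may assume that $t$ is large. Put $L=(\log t)^2$. We write $A\prec B$ if $|A|\le L^CB$, and call a quantity \emph{negligible} if it is $\Or(t^{-k})$ for every $k$. Constants, and the meaning of large $t$, may depend on $\ell$ and on the local functions and polynomials under consideration. They never depend on the initial configuration, on $s$, $x$ or $\rho$.

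The limit shape of the step, and the size of its fluctuations, are described by
\begin{equation}
g_s(z)=\max_{0\le r\le1}\big[sr(1-r)-rz\big],\qquad\gamma_s(r)=1+\big(sr^2(1-r)^2\big)^{1/3}.
\end{equation}
The maximizer $r_s(z)$ is the point of $[0,1]$ closest to $(1-z/s)/2$. Let $R_s=\lceil s+L\sqrt s\,\rceil$. Consider the clocks in a time interval of length $s$, and let $\xi$ be the corresponding step heights. We call the clocks \emph{good} if, for all $|x|,|y|\le10t$,
\begin{gather}
\xi(x-R_s,x)=0,\qquad\xi(x+R_s,x)=R_s,\label{eqCone}\\
|\xi(y,x)-g_s(x-y)|\le L\,\gamma_s(r_s(x-y)).\label{eqConc}
\end{gather}
Since $h(y)$ is nonincreasing and $h(y)+y$ is nondecreasing, (\ref{eqCone}) implies that the minimum in (\ref{eqEnvelope}) is attained in the \emph{cone} $|y-x|\le R_s$. The following lemma is proved in Appendix~\ref{AppStep}.

\begin{lem}\label{LemGood}
For $L^2\le s\le t$, the probability that the clocks are not good is negligible.
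\end{lem}

Fix a reference density $\rho\in[0,1]$ and put
\begin{equation}
\hat\xi(y,x)=\xi(y,x)-s\rho(1-\rho)+\rho(x-y),\quad d=x-y-(1-2\rho)s,\quad\kappa=L^2\gamma_s(\rho).
\end{equation}
Let $\hat g$ be obtained from $g_s(x-y)$ in the same way. A direct computation gives
\begin{equation}\label{eqGamma}
\begin{gathered}
s\big(r_s(x-y)-\rho\big)^2\le\hat g=\frac{d^2-(|x-y|-s)_+^2}{4s},\\
\gamma_s(r)\le\gamma_s(\rho)+\big(s(r-\rho)^2\big)^{1/3}.
\end{gathered}
\end{equation}
So for good clocks
\begin{equation}\label{eqParabola}
\Big|\hat\xi-\frac{d^2}{4s}\Big|\le\kappa+L\Big(\frac{d^2}s\Big)^{1/3}+\frac{(|x-y|-s)_+^2}{4s}.
\end{equation}
Since $LX^{1/3}\le X/8+CL^{3/2}$ for $X\ge0$, we also get
\begin{equation}\label{eqRough}
-\kappa\le\hat\xi\le\frac{d^2}s+2\kappa,\qquad\text{and}\qquad\hat\xi\ge\frac{d^2}{8s}-3\kappa\quad\text{in the cone.}
\end{equation}

\begin{defin}
Let $w_s(\rho)=L^4\sqrt{s\gamma_s(\rho)}$. A profile $h$ is \emph{$s$-localized} at $x\in[0,t]$ if there is a $\rho\in[0,1]$ with the following property. For all good clocks in an interval of length $s$ and all $|x'-x|\le L$, the minimum of $h(y)+\xi(y,x')$ is attained at some $y$ with $|x-y-(1-2\rho)s|\le w_s(\rho)$.
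\end{defin}

This is a property of finitely many values of $h$, and it does not involve the future clocks. A \emph{scale} is a number $s=2^{-j}t\ge L^{401}$ with $j\ge0$ an integer. Let $\mathcal G$ be the event that the clocks are good in $[t-s,t]$ for every scale $s$, and in $[t-2s,t-s]$ for every scale $s<t$. Its complement has negligible probability.

The proof has three ingredients. The first says that most sites are localized.

\begin{prop}[Localization]\label{PropLoc}
On $\mathcal G$, for every scale $s$, there are at most $Cs\log t$ sites $x\in[0,t]$ at which $h_{t-s}$ is not $s$-localized.
\end{prop}

The other two concern initial configurations of a special form. We say that $\eta_0$ is \emph{focused} for $(s,x,\rho)$ if there is an interval $I\subset\Z$ such that all sites $y\le\min I$ are occupied, all sites $y>\max I$ are empty, and
\begin{equation}\label{eqFocus}
|x-y-(1-2\rho)s|\le2w_s(\rho)\quad\text{for all }y\in I.
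\end{equation}

\begin{prop}[Bulk densities]\label{PropBulk}
Let $s\le t$, $\rho\le1/2$ and $\rho^2s\ge L^{400}$, and let $\eta_0$ be focused for $(s,x,\rho)$. Put $\e=(\rho/s)^{1/3}$. There is a linear functional $\Lambda$ on polynomials in $r$, with $\Lambda(1)=1$ and $\Lambda(r)=\E\eta_s(x)$, such that for every local $f$ and every $k\ge1$
\begin{equation}\label{eqBulk}
\E f(\tau_x\eta_s)-\Lambda(\Phi_f)\prec s^{-1},\qquad\Lambda\big((r-\rho)^k\big)\prec\e^k.
\end{equation}
\end{prop}

\begin{prop}[Low densities]\label{PropEdge}
Let $L^{401}\le s\le t$ and $\rho^2s<L^{400}$, and let $\eta_0$ be focused for $(s,x,\rho)$. Then $\E f(\tau_x\eta_s)-\Phi_f(\E\eta_s(x))\prec s^{-1}$ for every local $f$.
\end{prop}

\begin{cor}\label{CorLocal}
Let $s$ be a scale, and let the initial profile be $s$-localized at $x$. For every local $f$,
\begin{equation}
\E f(\tau_x\eta_s)-\Phi_f(\E\eta_s(x))\prec s^{-2/3}.
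\end{equation}
If $\Phi_f=0$, then $\E f(\tau_x\eta_s)\prec s^{-1}$.
\end{cor}
\begin{proof}
Let $I$ be the interval of sites $y$ in the definition of localization. Replace $h$ by $h^I=\min_{y\in I}[h(y)+(y-\cdot)_+]$. This restricts the minimum in (\ref{eqEnvelope}) to $I$, so for good clocks it does not change the heights near $x$ at time $s$. The new configuration is focused. By the symmetry $\eta(y)\mapsto1-\eta(1-y)$ we may assume $\rho\le1/2$. The factor $2$ in (\ref{eqFocus}) absorbs the shift by one site.

If $\rho^2s<L^{400}$, apply Proposition~\ref{PropEdge}. Otherwise apply Proposition~\ref{PropBulk} and expand $\Phi_f$ around $\rho$. This gives $\Lambda(\Phi_f)-\Phi_f(\Lambda(r))\prec\e^2\le s^{-2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
For $x\in[0,t]$, let $T_x$ be the largest scale $s$ such that $h_{t-s}$ is $s$-localized at $x$, and let $T_x=0$ if there is none. If $T_x=s<t$, then $h_{t-2s}$ is not $2s$-localized at $x$. So Proposition~\ref{PropLoc} gives, for every scale $s$,
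\begin{equation}
\sum_{0\le x\le t}\Pb(T_x=s)\prec s,\qquad\sum_{0\le x\le t}\Pb(T_x=0)\prec1.
\end{equation}
The event $\{T_x=s\}$ is determined at time $t-s$. On this event we apply Corollary~\ref{CorLocal} to the conditional law of the window at time $t$. Taking for $f$ the indicators of words, we see that this law is at distance $\prec s^{-2/3}$ from a Bernoulli measure. Taking differences of indicators of two words with the same number of particles, we see that it is at distance $\prec s^{-1}$ from its symmetrization. The sets $\Ex$ and $\Mx$ are convex, hence
\begin{equation}
\sum_x\dist(\mu_{t,x},\Ex)\prec1+\sum_s s\cdot s^{-1},\qquad
\sum_x\dist(\mu_{t,x},\Mx)\prec1+\sum_s s\cdot s^{-2/3}.
\end{equation}
There are $\Or(\log t)$ scales, and the theorem follows.
\end{proof}

Averaging Theorem~\ref{ThmMain} over a translation invariant initial law, and using convexity again, gives the upper bounds in Theorem~\ref{ThmInvariant}.

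\begin{proof}[Proof of Corollary~\ref{CorPeriodic}]
Here constants may depend on the period. The function $h(y)+\rho y$ is bounded. By (\ref{eqRough}) with $s=t$, a minimizer in the cone has $d^2\le Ct\kappa$. So $h$ is $t$-localized at $0$, and Corollary~\ref{CorLocal} applies. Its second statement shows that $\E\eta_t(y)-\E\eta_t(0)\prec t^{-1}$ for $y$ in one period. The average of $\E\eta_t(y)$ over a period is $\rho$, so the first statement gives the claim.
\end{proof}

\subsubsection*{Proof of the localization}
\begin{proof}[Proof of Proposition~\ref{PropLoc}]
We work on $\mathcal G$. For $-t\le x\le2t$, let $y_t(x)$ be the leftmost minimizer of $h_0(y)+\xi_{0,t}(y,x)$ in the cone, and put $\rho(x)=r_t(x-y_t(x))$.

\emph{Step 1: $\rho(x)$ has bounded variation.} Suppose that $x<x'$ and $y=y_t(x)>y'=y_t(x')$. Then both $y$ and $y'$ lie in both cones. For the target $x$, the point $y$ is strictly better than $y'$. By (\ref{eqMonge}) the same holds for $x'$, a contradiction. So $y_t$ is nondecreasing, which gives the Oleinik type inequality
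\begin{equation}
\rho(x+1)-\rho(x)\ge-\frac1{2t}.
\end{equation}
As $0\le\rho(x)\le1$, its total variation on $[-t,2t]$ is at most $4$. For an integer $1\le W\le t$ this yields $\sum_{0\le x\le t}|\rho(x\pm W)-\rho(x)|\le4W$. Therefore all but $Cs\log t$ sites $x\in[0,t]$ satisfy
\begin{equation}\label{eqRegular}
|\rho(x\pm W)-\rho(x)|\le W/s\quad\text{for all powers of two }W\le t.
\end{equation}

\emph{Step 2: geodesics are straight.} Fix $x\in[-t,2t]$. Given $y_{2s}=y_{2s}(x)$, use (\ref{eqEnvelope}) to choose $y_s=y_s(x)$ with $|y_s-x|\le R_s$ and
\begin{equation}\label{eqSplit}
\xi_{t-2s,t}(y_{2s},x)=\xi_{t-2s,t-s}(y_{2s},y_s)+\xi_{t-s,t}(y_s,x).
\end{equation}
By induction, $y_s$ minimizes $h_{t-s}(y)+\xi_{t-s,t}(y,x)$. Put $\rho_s=r_s(x-y_s)$.

The identity (\ref{eqSplit}) also holds for $\hat\xi$ with reference density $\rho_{2s}$. Let $\kappa=L^2\gamma_s(\rho_{2s})$. On the left side $|d|\le R_{2s}-2s$, so this side is at most $C\kappa$ by (\ref{eqRough}). The first term on the right is at least $-\kappa$. Hence the second term has $d^2\le Cs\kappa$, and
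\begin{equation}
|\rho_s-\rho_{2s}|\le CL\sqrt{\gamma_s(\rho_{2s})/s}.
\end{equation}
Let $\Delta$ be the maximum of $|\rho_{s'}-\rho(x)|$ over the scales $s'\ge s$. Note that $\sqrt{\gamma_s(r)/s}$ is comparable to $s^{-1/2}+(r(1-r)/s)^{1/3}$. Summing geometric series over the scales, we get $\Delta\le CL\sqrt{\gamma_s(\rho(x))/s}+CL(\Delta/s)^{1/3}$. Thus $\Delta\le CL^{3/2}\sqrt{\gamma_s(\rho(x))/s}$, and
\begin{equation}\label{eqStraight}
|x-y_s(x)-(1-2\rho(x))s|\le CL^{3/2}\sqrt{s\gamma_s(\rho(x))}.
\end{equation}

\emph{Step 3: (\ref{eqRegular}) implies localization.} Let $x$ satisfy (\ref{eqRegular}). Put $\rho=\rho(x)$, $w=w_s(\rho)$ and $y_*=x-(1-2\rho)s$, and let $W$ be the power of two in $[w/L,2w/L)$. By (\ref{eqGamma}), $\gamma_s(\rho(x\pm W))\le CL^2\gamma_s(\rho)$. So the right side of (\ref{eqStraight}) at $x\pm W$ is at most $W$. The minimizers $y_\pm=y_s(x\pm W)$ therefore satisfy $|y_\pm-y_*|\le4W$.

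Write $\xi=\xi_{t-s,t}$, and let $\xi'$ come from any other good clocks. Let $|x'-x|\le L$, and let $y$ minimize $h_{t-s}(y)+\xi'(y,x')$ in the cone. Suppose that $Y=y-y_*>w$. Adding the minimality of $y$ to that of $y_+$ gives
\begin{equation}\label{eqFour}
\hat\xi'(y,x')+\hat\xi(y_+,x+W)-\hat\xi'(y_+,x')-\hat\xi(y,x+W)\le0.
\end{equation}
We apply (\ref{eqParabola}) to the four terms. The parabolas add up to
\begin{equation}
\frac{(x+W-x')(y-y_+)}{2s}\ge\frac{WY}{8s}.
\end{equation}
In each term $|d|\le2Y$, and the distance between the two points exceeds $s$ by at most $2W$. So the errors add up to at most $CW^2/s+CL(Y^2/s)^{1/3}$. This is less than $WY/(8s)$, because $Y\ge LW/2$ and $W\ge L^3\sqrt s$. We have contradicted (\ref{eqFour}). The case $y-y_*<-w$ is excluded in the same way, using $y_-$.
\end{proof}

\subsubsection*{Proof of the estimate for bulk densities}
\begin{proof}[Proof of Proposition~\ref{PropBulk}]
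Put $N=\rho^2s$, $w=w_s(\rho)$ and $\delta=L^5\e$. Then
\begin{equation}
\e=\rho N^{-1/3},\qquad w\le2L^4s\e,\qquad s\delta^3/\rho=L^{15},\qquad\delta\le\rho/L.
\end{equation}

\emph{Step 1: reductions.} Translate space and heights so that $h(y)+\rho y$, $y\in I$, is minimal at $y=0$, with $h(0)=0$. By Lemma~\ref{LemGood} and translation invariance, the bounds (\ref{eqRough}) hold for $y\in I$ and all targets $x'$ with $|x'-x|\le L$, outside an event of negligible probability. We have
\begin{equation}
h_s(x')-s\rho\br+\rho x'=\min_{y\in I}\big[h(y)+\rho y+\hat\xi(y,x')\big].
\end{equation}
With $n_*=s\rho\br-\rho x=N+\Or(L^4N^{2/3})$, it follows that
\begin{equation}\label{eqHeight}
|h_s(x')-n_*|\le CL^8N^{1/3}\quad\text{outside this event.}
\end{equation}
It also follows that a minimizer has $h(y)\le CL^8N^{1/3}+C\rho w\le N/2$. So we may remove from $I$ the sites with $h(y)>N/2$ and replace $h$ by the new $h^I$, with negligible error. After this, the particles with labels above $N/2$ occupy consecutive sites.

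Let $\Nn=\{n\in\Z:|n-n_*|\le L^9N^{1/3}\}$. We use Proposition~\ref{PropSeries} with $n\in\Nn$, $m=n+x$ and $b=\max I$.

\emph{Step 2: a crude bound on the kernel.} Let $a\le y\le b$ and $\bar y=\max(y,\min I)$. Put $d=x-\bar y-(1-2\rho)s$, so that $|d|\le Cw$. The two exponents in $\Omega_y$ satisfy
\begin{equation}
\begin{aligned}
n-h(y)&\le n':=n+\rho\bar y=\rho^2s-\rho d+(n-n_*),\\
m-h(y)-y&\le m':=m-\br\bar y=\br^2s+\br d+(n-n_*).
\end{aligned}
\end{equation}
By our choice of parameters, $0\le n'\le s(\rho+\delta/2)^2$ and $0\le m'\le s(\br+\delta/2)^2$. We have $|\theta_0|\le1\le|\theta_1|$ on $\Gamma_+$ and $|\theta_1|\le1\le|\theta_0|$ on $\Gamma_-$. So, with $\Omega(z)=|e^{-sz}||\theta_1(z)|^{n'}|\theta_0(z)|^{-m'}$, we get $|\Omega_y|\le\Omega$ on $\Gamma_+$ and $|\Omega_y|\ge\Omega$ on $\Gamma_-$.

The function $-z+\rho^2\log\theta_1-\br^2\log\theta_0$ has derivative $z^2/((\rho+z)(\br-z))$. The function $\rho\log\theta_1+\br\log\theta_0$ has derivative $-z/((\rho+z)(\br-z))$. Hence
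\begin{equation}
|\log\Omega(\pm\delta)|\le\frac C\rho\big(s\delta^3+|d|\delta^2+|n-n_*|\delta\big)\le CL^{15}.
\end{equation}
For $v\in\Gamma_+$ put $X=\Re v-\delta$. Then $|\theta_0(v)|$ is constant, $|\rho+v|^2=(\rho+\delta)^2+2X$ and $|v-\delta|^2\le2X$. So
\begin{equation}
\log\frac{\Omega(v)}{\Omega(\delta)}\le-sX+\frac{n'X}{(\rho+\delta)^2}\le-c\,\frac{s\delta}\rho\,|v-\delta|^2.
\end{equation}
For $u\in\Gamma_-$ put $X=-\delta-\Re u$. Then $|\theta_1(u)|$ is constant, $|\br-u|^2=(\br+\delta)^2+2X$ and $|u+\delta|^2\le2\rho X$. So
\begin{equation}
\log\frac{\Omega(-\delta)}{\Omega(u)}\le-sX+\frac{m'X}{(\br+\delta)^2}\le-c\,\frac{s\delta}\rho\,|u+\delta|^2.
\end{equation}
The sum (\ref{eqKernel}) has $\Or(t^2)$ terms, and $1/\delta\le t$. Since $s\delta/\rho=L^{15}/\delta^2$, we conclude that
\begin{equation}\label{eqCrude}
|\mathcal K(v,u)|\le\exp\big(CL^{15}-(|u|^2+|v|^2)/\delta^2\big).
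\end{equation}

\emph{Step 3: truncation of the series.} In the $k$th term of (\ref{eqSeries}) put $Z=\sum_i(|u_i|^2+|v_i|^2)/\delta^2$. Write $1/(v-u)=\int_0^\infty e^{-vy}e^{uy}\,\dx y$. The Cauchy--Schwarz inequality for Gram determinants, Hadamard's bound for the $u_i$, and Cauchy's formula for the $v_i$ give
\begin{equation}
\bigg|\det\bigg[\frac1{v_j-u_i}\bigg]\bigg|\le(2\delta)^{-k}\prod_{i<j}\frac{|v_i-v_j|}{|v_i+\bar v_j|}
\le(2\delta)^{-k}\exp\bigg(-\sum_{i<j}\frac{\delta^2}{|v_i|^2+|v_j|^2}\bigg).
\end{equation}
In the second inequality we used $|v_i+\bar v_j|^2-|v_i-v_j|^2=4\Re v_i\Re v_j\ge4\delta^2$. By Jensen's inequality the last sum is at least
\begin{equation}
\frac{k^2(k-1)}{4Z}\ge\frac{k\sqrt{k-1}}2-\frac Z4.
\end{equation}
Suppose that all the ratios $(1+\sigma_lv_i)/(1+\sigma_lu_i)$ are $\Or(t)$. Then the $k$th integrand is at most
\begin{equation}\label{eqTerm}
\exp\big(CL^{15}k-\tfrac12k\sqrt{k-1}-\tfrac34Z\big).
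\end{equation}
The sum over $k$ of the integrals of (\ref{eqTerm}) is at most $e^{CL^{45}}$, and the part with $Z>L^{46}$ is negligible.

Let $F^\flat_{n,m}$ be the series (\ref{eqSeries}) restricted to $Z\le L^{46}$. There $|u_i|,|v_i|\le L^{28}\e$. So $F^\flat_{n,m}$ is analytic and bounded by $e^{CL^{45}}$ on the polydisc $|\sigma_l|\le U_0:=1/(2L^{28}\e)$.

Call $\sigma$ \emph{admissible} if $\sigma\in[1/\rho,U_0]$, or if $\sigma=\sigma(p)$ with $p$ complex and $|p|\le1$. On $\Gamma_-$ we have $|1+\sigma u|\ge1-\sigma\delta\ge1/2$ in the first case. In the second case $|\sigma|\le2$ and $|1+\sigma u|=|1-p(\rho+u)|/|1-p\rho|\ge1/3$. Hence, for admissible parameters, the full series converges, is analytic in the $p$'s, and differs from $F^\flat_{n,m}$ by a negligible amount.

\emph{Step 4: the bound from slow particles.} We claim that
\begin{equation}\label{eqKey}
|F^\flat_{n,m}|\le C\quad\text{on the polydisc }|\sigma_l|\le U:=\frac1{L^{121}\e}.
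\end{equation}
Note that $1/\rho\le U/2$, since $N\ge L^{400}$. Let $K=\lceil L^{46}\rceil$, and let $Q$ be the Taylor polynomial of $F^\flat_{n,m}$ of degree less than $K$ in each variable. On the polydisc of radius $U_0/4$, the difference between them is at most $C4^{-K}e^{CL^{45}}\le1$. On the real box $[1/\rho,U_0/4]^q$ the function $F_{n,m}$ is a probability, so $|Q|\le3$ there.

By Bernstein's lemma, a polynomial of degree at most $K$ which is bounded by $1$ on $[-1,1]$ is bounded by $|z+\sqrt{z^2-1}|^K$ at a complex point $z$, with the branch of modulus at least one. It is therefore bounded by an absolute constant within distance $2/K^2$ of the interval. The disc $|\sigma|\le U$ lies within distance $2U\le(U_0/4-1/\rho)/K^2$ of $[1/\rho,U_0/4]$. Applying the lemma in each variable in turn proves (\ref{eqKey}).

Consequently the function
\begin{equation}
A(\sigma_1,\ldots,\sigma_q)=\sum_{n\in\Nn}F^\flat_{n,n+x}(\sigma_1,\ldots,\sigma_q)
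\end{equation}
is analytic, and $A\prec N^{1/3}$, on the polydisc of radius $U$.

\emph{Step 5: second differences.} Two values of $\sigma$ act as shifts. The value $\sigma_+=1/\rho$ adds a particle of rate one, which by Step~1 is the next particle of $\eta_0$. The value $\sigma_-=\sigma(1)=-1/\br$ moves every particle by one site. So, if $\sigma_+$ occurs $i$ times and $\sigma_-$ occurs $j$ times,
\begin{equation}\label{eqShift}
F_{n,m}(\sigma_+,\ldots,\sigma_-,\ldots,\sigma(p_1),\sigma(p_2),\ldots)=\E\,G_{\lambda}(p_1,p_2,\ldots),
\end{equation}
where $\lambda=\lambda^{n+i,m-j}$ at time $s$. The right side is a polynomial, so this holds for complex $|p_l|\le1$.

On functions $\psi$ of one variable $\sigma$, define the linear functionals
\begin{equation}
\mathsf D_k\psi=[p^k]\,\psi(\sigma(p))\ \ (k\ge1),\quad\nabla\psi=\psi(\sigma_-)-\psi(0),\quad
\mathsf S\psi=\frac{\psi(\sigma_+)-\psi(\sigma_-)}{\sigma_+-\sigma_-}.
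\end{equation}
They vanish on constants. By Cauchy's formula on $|p|=1$, they use only admissible values of $\sigma$.

We apply one functional in each variable of $A$. Write $\mathsf D_\alpha=\mathsf D_{\alpha_1}\otimes\cdots\otimes\mathsf D_{\alpha_q}$. By (\ref{eqShift}) and (\ref{eqHeight}), the following hold up to negligible errors:
\begin{equation}\label{eqIdent}
\begin{gathered}
\mathsf D_\alpha A=\E J_\alpha(\tau_x\eta_s),\qquad
(\nabla\otimes\mathsf D_\alpha)A=\E\big[J_\alpha(\tau_{x-1}\eta_s)-J_\alpha(\tau_x\eta_s)\big],\\
(\nabla\otimes\nabla)A=\E\big[\eta_s(x-1)-\eta_s(x)\big].
\end{gathered}
\end{equation}
So the mean of each function in (\ref{eqSecond}) is obtained by applying at least two functionals to $A$.

If we apply at least two functionals and one of them is $\mathsf S$, the result is negligible. Indeed, by (\ref{eqShift}), $\mathsf S$ compares the index pairs $(n+1,n+x)$ and $(n,n+x-1)$, so the sum over $\Nn$ telescopes. Suppose that the bound (\ref{eqHeight}) holds. At the lower end of $\Nn$ all partitions which occur are empty, so $G_\lambda=1$, and any remaining functional gives zero. At the upper end they have more than $L$ cells, so the coefficients we extract vanish by (\ref{eqSchur}). These coefficients are bounded in $\lambda$, so the event where (\ref{eqHeight}) fails contributes a negligible amount.

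In the first two variables we may therefore replace $\mathsf D\in\{\mathsf D_k,\nabla\}$ by $\mathsf D-\beta\mathsf S$, where $\beta$ is the value of $\mathsf D$ on the function $\psi(\sigma)=\sigma$. We have $|\beta|\le2$. The new functional vanishes on affine functions. If $|\psi|\le1$ on the disc of radius $U$, then $\psi$ differs from its affine part by at most $2|\sigma|^2/U^2$ for $|\sigma|\le U/2$. Hence $|(\mathsf D-\beta\mathsf S)\psi|\le C/(\rho U^2)$. Using this in both variables, we bound the mean of each function in (\ref{eqSecond}) by
\begin{equation}
\frac{C\sup|A|}{\rho^2U^4}\prec\frac{N^{1/3}\e^4}{\rho^2}=\frac1s.
\end{equation}
Steps 2--5 are unchanged if $x$ is moved by a bounded amount. So the same bound holds for every fixed second difference.

The polynomials $1$, $r$ and $r^k(1-r)$, $k\ge1$, form a basis. Define $\Lambda$ on it by the values $1$, $\E\eta_s(x)$ and $\E J_k(\tau_x\eta_s)$. Lemma~\ref{LemDecomp} now gives the first bound in (\ref{eqBulk}).

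\emph{Step 6: the moments of $\Lambda$.} Take $q=1$ and set
\begin{equation}
\Psi_\sigma(r)=\frac{-\sigma r(1-r)}{1+\sigma(r-\rho)}.
\end{equation}
Then $\Psi_{\sigma(p)}(r)=\sum_{k\ge1}p^kr^k(1-r)$, $\Psi_{\sigma_-}(r)=r$ and $\Psi_{\sigma_+}(r)=r-1$. The inverse of $\sigma(p)$ is $p=-\sigma/(1-\rho\sigma)$. So (\ref{eqIdent}) gives $[\sigma^j]A=\Lambda([\sigma^j]\Psi_\sigma)$ for each fixed $j\ge1$. By (\ref{eqShift}) and (\ref{eqHeight}), also $A(\sigma_\pm)-A(0)=\Lambda(\Psi_{\sigma_\pm})$. Both hold up to negligible errors.

The remainder of the Taylor series of $\Psi_\sigma$ after degree $k$ is $(-\sigma)^k(r-\rho)^k\Psi_\sigma$. Comparing it with the remainder of $A$ at $\sigma_\pm$, we get
\begin{equation}
|\sigma_\pm|^k\,\Lambda\big((r-\rho)^k\Psi_{\sigma_\pm}\big)\prec N^{1/3}\big(|\sigma_\pm|/U\big)^{k+1}.
\end{equation}
Since $\Psi_{\sigma_-}-\Psi_{\sigma_+}=1$ and $|\sigma_\pm|\le1/\rho$, it follows that $\Lambda((r-\rho)^k)\prec N^{1/3}\e^{k+1}/\rho=\e^k$.
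\end{proof}

\subsubsection*{Proof of the estimate for low densities}
\begin{proof}[Proof of Proposition~\ref{PropEdge}]
Put $\rho_1=2L^{200}/\sqrt s\le1/2$ and $y_1=\lceil x-(1-2\rho_1)s\rceil$. Since $w_s(\rho)\le L^{72}\sqrt s$, we have $\max I\le y_1$. So $\eta_0$ is sitewise below the step at $y_1$. This step is focused for $(s,x,\rho_1)$, and Proposition~\ref{PropBulk} applies to it.

Fix a window around $x$. The indicator that it contains at least two particles is increasing, and its $\Phi$ is divisible by $r^2$. By (\ref{eqBulk}) and monotonicity, we get for our process
\begin{equation}\label{eqTwo}
\E\eta_s(x)\prec s^{-1/2},\qquad\Pb(\text{at least two particles in the window at time }s)\prec s^{-1}.
\end{equation}

By (\ref{eqConc}) for the step, at most $n_1=\lceil L^{401}\rceil$ particles reach the window by time $s$, except with negligible probability. So we may delete all particles but the first $n_1$. For $y$ near $x$, let $H(s)$ be the mean number of particles to the right of $y$ in this finite system. Conditioning on the number of attempted jumps gives
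\begin{equation}
H(s)=\sum_{k\ge0}e^{-n_1s}\frac{(n_1s)^k}{k!}\,b_k,\qquad0\le b_k\le n_1,
\end{equation}
with $b_k$ independent of $s$. The second derivatives of the Poisson weights with respect to their mean $n_1s$ have absolute sum at most $2/(n_1s)$. Hence $|H''(s)|\le2n_1^2/s$.

On the other hand, $H''(s)$ is the mean of $\mathcal L[\eta(y)(1-\eta(y+1))]$. This function equals $\eta(y-1)-\eta(y)$ unless $[y-1,y+2]$ contains at least two particles. With (\ref{eqTwo}) we get $\E[\eta_s(y-1)-\eta_s(y)]\prec s^{-1}$.

Finally, write $f=c_0+\sum_yc'_y\eta(y)+f_2$, where $f_2$ vanishes when the support of $f$ contains at most one particle. Then $\Phi_f(r)=c_0+r\sum_yc'_y+\Or(r^2)$. The claim follows from the last bound and (\ref{eqTwo}).
\end{proof}

\section{Lower bounds}\label{SectLower}
We complete the proof of Theorem~\ref{ThmInvariant}. By the Markov property, $D_\Ex$ and $D_\Mx$ are nonincreasing. For a translation invariant initial law, normalize $h_0(0)=0$ and let $j(u)=\E J_1(\eta_u)$, so that $\E h_t(0)=\int_0^tj(u)\,\dx u$.

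The function $\mathcal LJ_1$ depends on four consecutive sites and has $\Phi_{\mathcal LJ_1}=0$, so its mean vanishes under every law in $\Ex$. The mean of $J_1$ is at most $1/4$ under every law in $\Mx$. Therefore
\begin{equation}\label{eqTest}
|j'(u)|\le CD_\Ex(t),\qquad j(u)-\tfrac14\le D_\Mx(t)\qquad\text{for }u\ge t.
\end{equation}

Let $V_u=\min_y[-y/2+\xi_{0,u}(y,0)]$, and let $h^{\rm st}$ be the process started from $\nu_{1/2}$. Jensen's inequality in (\ref{eqEnvelope}) gives
\begin{equation}\label{eqJensen}
V_u\ge\E\big[h^{\rm st}_u(0)\,\big|\,\text{clocks}\big],\qquad\text{hence}\qquad\E V_u\ge u/4.
\end{equation}

\begin{proof}[Proof of the lower bound on $D_\Ex$]
Start from alternating blocks of $T=\lceil Kt\rceil$ particles and $T$ holes, shifted uniformly at random. By finite speed of propagation, $j(u)\le C(1+u)/T$. Choose the constant $K$ so that $j\le1/16$ on $[0,t]$. Since $h_0(y)\ge-y/2-T$, (\ref{eqJensen}) gives $\int_0^{8T}j\ge T$. So $j$ reaches $1/8$ in $[t,8T]$, and $j'\ge1/(128T)$ somewhere in this interval. Now apply (\ref{eqTest}).
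\end{proof}

\begin{proof}[Proof of the lower bound on $D_\Mx$]
Start from one of the two alternating configurations, chosen at random. Then $|h_u(0)-V_u|\le1/2$. Let $\mathcal A_2$ be the Airy$_2$ process and $B$ an independent two-sided Brownian motion, and put
\begin{equation}
Y_0=\max_{y\in\R}\big[\mathcal A_2(y)-y^2\big],\qquad Y_1=\max_{y\in\R}\big[\mathcal A_2(y)-y^2+\sqrt2B(y)\big].
\end{equation}
We use three known facts.
\begin{enumerate}
\item[(1)] The variable $2^{4/3}u^{-1/3}(u/4-h_u(0))$ converges in law to $Y_0$, which has a rescaled GOE Tracy--Widom distribution~\cite[Theorem~2.2]{CFS18}.
\item[(2)] $Y_1$ has the Baik--Rains distribution~\cite[Corollary~2.3]{CFS18}, whose mean is zero~\cite[Proposition~2.1]{BR00}.
\item[(3)] The variance of $h^{\rm st}_u(0)$ is $\Or(u^{2/3})$~\cite{BS10}.
\end{enumerate}
If $y_0$ is a maximizer for $Y_0$, then $Y_1\ge Y_0+\sqrt2B(y_0)$, with strict inequality with positive probability. So $\E Y_0<\E Y_1=0$. By (\ref{eqJensen}) and (3), the positive part of $u^{-1/3}(u/4-V_u)$ is bounded in $L^2$. With (1) and Fatou's lemma this gives the left inequality in
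\begin{equation}
cu^{1/3}\le\E h_u(0)-u/4\le Cu^{1/3},\qquad u\text{ large}.
\end{equation}
The right inequality follows from $h_u(0)\le\xi_{0,u}(0,0)$ and (\ref{eqMean}) below. For a large constant $K$ we obtain $\int_t^{Kt}(j(u)-\frac14)\,\dx u\ge t^{1/3}$. By (\ref{eqTest}), $D_\Mx(t)\ge t^{-2/3}/K$.
\end{proof}

\appendix
\section{Concentration for the step initial condition}\label{AppStep}
Let $T(n,m)$ be the last passage time across an $n\times m$ array of independent exponential variables of mean one. For $x\ge0$ and $n\ge1$,
\begin{equation}
\Pb\big(\xi_{0,s}(0,x)\ge n\big)=\Pb\big(T(n,n+x)\le s\big).
\end{equation}
Moreover, $T(n,m)$ is distributed as the largest eigenvalue of the Laguerre unitary ensemble with parameters $n$ and $m$~\cite{Jo00}. Theorem~2 of~\cite{LR10} states that, for $m\ge n\ge1$ and $0<\epsilon\le1$,
\begin{equation}
\begin{aligned}
\Pb\big(T(n,m)\ge(1+\epsilon)(\sqrt n+\sqrt m)^2\big)&\le Ce^{-cb},\\
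\Pb\big(T(n,m)\le(1-\epsilon)(\sqrt n+\sqrt m)^2\big)&\le Ce^{-cb^2},
\end{aligned}
\end{equation}
where $b=\sqrt{nm}\,\epsilon^{3/2}\min\{\epsilon^{-1/2},(m/n)^{1/4}\}$ and $c,C$ are absolute constants. Taking $\epsilon=am^{-1/2}n^{-1/6}$ gives
\begin{equation}\label{eqLR}
\Pb\Big(\big|\sqrt{T(n,m)}-\sqrt n-\sqrt m\big|\ge2an^{-1/6}\Big)\le Ce^{-ca},\qquad1\le a\le\sqrt m.
\end{equation}
Summing this bound over $n=m\ge u/4$ yields
\begin{equation}\label{eqMean}
\E\,\xi_{0,u}(0,0)\le u/4+Cu^{1/3},\qquad u\ge1.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{LemGood}]
There are $\Or(t^2)$ conditions, so it is enough to treat each one. A condition in (\ref{eqCone}) fails only if the first particle or the first hole of a step makes more than $R_s$ jumps. This is a Poisson tail, of size at most $e^{-cL^2}$.

For (\ref{eqConc}) we may take $y=0$ and, by particle-hole symmetry, $x\ge0$. Put $g=g_s(x)$ and $\gamma=\gamma_s(r_s(x))$. Then $g=s\,r_s(x)^2\le4\gamma^3$. Also $\sqrt g+\sqrt{g+x}\ge\sqrt s$, with equality if $g>0$.

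For the upper tail take $n=\lfloor g+L\gamma\rfloor+1\le2L\gamma^3$. Then
\begin{equation}
\sqrt n+\sqrt{n+x}-\sqrt s\ge\frac{L\gamma}{2\sqrt n}\ge cL^{2/3}n^{-1/6}.
\end{equation}
For the lower tail we may assume $g>L\gamma$, which forces $g\ge cL^{3/2}$. Take $n=\lceil g-L\gamma\rceil$. Then $\sqrt s-\sqrt n-\sqrt{n+x}\ge\sqrt g-\sqrt n$. This is at least $cLn^{-1/6}$ if $n\ge g/2$, and at least $c\sqrt g\ge cL^{3/4}$ otherwise.

In both cases $n+x\ge s/8\ge L^2/8$. So (\ref{eqLR}) applies with $a=cL^{2/3}=c(\log t)^{4/3}$, and the resulting bound is negligible.
\end{proof}

\end{document}
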